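\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}

\title[Products of two primes of size $O(q)$]{On products of two primes of size $O(q)$ in every residue class modulo $q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s, Odlyzko and S\'ark\"ozy conjectured that every non-zero residue class modulo a large prime $q$ is a product of two primes not exceeding $q$. We prove this up to a constant factor outside a very thin set of moduli: for each $\epsilon>0$ there is a $C$ such that, for all but $O(X^{\epsilon})$ primes $q\leq X$, every non-zero class is a product of two primes not exceeding $Cq$. The result is unconditional and lies beyond the range in which the Generalised Riemann Hypothesis can be applied. The proof combines the Maynard--Tao sieve, a dense model built from the exceptional moduli themselves, and expansion in $\SL_2(\F_q)$. With as few exceptions, we also find a product of three primes below $q^{2-\delta}$ in every non-zero class.
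\end{abstract}

\maketitle

\section{Introduction and statements of results}

This paper concerns the representation of residue classes by products of small primes. For a modulus $q$ let $G_q=(\Z/q\Z)^*$, and let $E_k(x)\subset G_q$ be the set of classes containing a product $p_1\cdots p_k$ of primes $p_i\leq x$. Linnik's theorem says that $E_1(q^{L})=G_q$ for an absolute constant $L$. The basic open problem for $k\geq 2$ is the conjecture of Erd\H{o}s, Odlyzko and S\'ark\"ozy \cite{EOS} that
\begin{equation}\label{conj}
E_2(q)=G_q
\end{equation}
for every large prime $q$.

Most work on \eqref{conj} either allows more prime factors or gives up some of the classes. Following Walker \cite{Wa} and Ramar\'e and Walker \cite{RW}, Szab\'o \cite{Sz} proved for large primes $q$ that $E_6(q)=E_3(q^{6/5+\epsilon})=G_q$ and that $E_2(q)$ has density at least $3/8+o(1)$. Matom\"aki and Ter\"av\"ainen \cite{MT} improved these results to $E_3(q)=G_q$ and $11/16+o(1)$. For powers of a fixed prime, Banks and Shparlinski \cite{BS} showed that $E_2(q)$ has density $1+o(1)$. The analogue of \eqref{conj} over large finite fields follows from work of Sawin \cite{Sa}. Averaging over the modulus, Friedlander, Kurlberg and Shparlinski \cite{FKS} showed that there are $O(X\log^2X)$ pairs $(q,a)$ with $q\in(X,2X]$ prime and $a\in G_q\setminus E_2(q)$. This still allows every modulus to have a missing class.

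Information about zeros of $L$-functions has recently improved a great deal: the half-plane $\Re s>7/8$ is shown to be zero-free in \cite{OA}, and a proof of the Generalised Riemann Hypothesis (GRH) has been announced \cite{Al}. However, GRH is not known to imply \eqref{conj}. It gives $E_2(q(\log q)^{2+\epsilon})=G_q$, by a theorem of Tur\'an \cite{Tu} and the pigeonhole principle. Once $x=o(q\log q)$, no bound for individual character sums is enough. Indeed, by Parseval's identity the non-principal characters, taken in absolute value, then contribute at least $(1+o(1))\pi(x)$ to the number of solutions of $p_1p_2\equiv a$, and this exceeds the main term $\pi(x)^2/(q-1)$. Sieves, on the other hand, meet the parity problem. Both obstacles are discussed in \cite{Ba}. We know of no published result, even on GRH, that gives $E_2(x)=G_q$ with $x=o(q\log q)$ for infinitely many primes $q$.

Our main result reaches the order of magnitude in \eqref{conj}.

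\begin{theorem}\label{t1}
For every $\epsilon>0$ there is a constant $C=C(\epsilon)$ such that
\[
E_2(Cq)=G_q
\]
for all but $O_\epsilon(X^{\epsilon})$ primes $q\leq X$.
\end{theorem}

In particular, if $\psi(q)$ tends to infinity, however slowly, then $E_2(q\psi(q))=G_q$ for all but $X^{o(1)}$ primes $q\leq X$. We do not prove \eqref{conj} itself, since the argument needs both the constant $C$ and the exceptional set.

Here is an outline. Suppose that $Q^\epsilon$ primes $q\in(Q,2Q]$ each have a missing class $a_q$. A class $b$ has many representatives $b+vq$ below $Cq$, and the weights of Maynard \cite{Ma} and Tao make the expected number of primes among them large. We apply these weights to $b$ and to $a_q/b$ simultaneously. It could still happen that half of the classes contain all the primes and that $b\mapsto a_q/b$ exchanges the two halves. This is the form the parity problem takes here.

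To exclude it, we show that, for most exceptional $q$, the number of primes in the class $b$ is well approximated by a function that has been averaged over at least $Q^{\epsilon/2}$ additive shifts. The shifts are multiples of differences between the exceptional moduli. We cannot show that this function is constant, and we do not need to. By expansion in $\SL_2(\F_q)$, any two functions averaged in this way are uncorrelated along the hyperbola $bb'=a_q$. The only fact used about the distribution of primes is the Siegel--Walfisz theorem.

The approximation step is a transference argument in the manner of Green and Tao \cite{GT}, and it uses the densification idea of Conlon, Fox and Zhao \cite{CFZ}. A different, multiplicative, transference principle was applied to this problem in \cite{MT}. The estimate on hyperbolas is a weighted form of a theorem of Bourgain \cite{Bo}; see also Shkredov \cite{Sh}.

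The same proof keeps both primes below $q$ if a bounded cofactor is allowed.

\begin{theorem}\label{t2}
For every $\epsilon>0$ there is a constant $C=C(\epsilon)$ such that, for all but $O_\epsilon(X^{\epsilon})$ primes $q\leq X$, every $a\in G_q$ is congruent to $2^np_1p_2$ for some primes $p_1,p_2\leq q$ and some integer $0\leq n\leq C$.
\end{theorem}

Our last result is about the least product of three primes in a progression. The theorems of \cite{Sz} and \cite{MT} bound it by $q^{18/5+\epsilon}$ and $q^3$ respectively. Klurman, Mangerel and Ter\"av\"ainen \cite{KMT} obtained $q^{2+\epsilon}$ outside a very sparse set of primes $q$. The exponent $2$ is the square-root barrier, and is also what GRH gives. We pass it by a power of $q$.

\begin{theorem}\label{t3}
For every $\epsilon>0$ there is a $\delta>0$ such that, for all but $O_\epsilon(X^{\epsilon})$ primes $q\leq X$, every $a\in G_q$ contains a product $p_1p_2p_3\leq q^{2-\delta}$ of primes $p_i\leq q$.
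\end{theorem}

All three theorems depend on a power saving for incomplete Kloosterman sums of length $Q$ to a modulus made up of several primes of size $Q$. This is Lemma \ref{kloos}.

\section{Notation and some basic inequalities}

We write $\E$ for an average over a finite set, $e(z)=e^{2\pi iz}$ and $e_q(z)=e(z/q)$. The letters $p$ and $q$ denote primes. In $\F_q$ we use the convention $1/0=0$. For $g:\F_q\to\mathbb{C}$ let $\hat g(\lambda)=\E_{x\in\F_q}g(x)e_q(-\lambda x)$.

A function on $\Z$ has \emph{Fourier norm} at most $K$ if it is a finite sum $\sum_i c_ie(\alpha_ix)$ with real $\alpha_i$ and $\sum_i|c_i|\leq K$. This norm is submultiplicative and bounds the supremum. Suppose that we restrict such a function to an interval of at most $q$ integers and extend it by zero to a function $g$ on $\F_q$. Summing geometric series gives
\begin{equation}\label{completion}
\sum_{\lambda\in\F_q}|\hat g(\lambda)|\ll K\log q.
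\end{equation}

We use two standard consequences of the Cauchy--Schwarz inequality. Let $h=(h_1,\dots,h_m)$ range over $\mathcal{H}^m$, and let $\beta_l(h)$ be bounded by $1$ and independent of $h_l$. One application for each coordinate gives
\begin{equation}\label{box}
\Big|\E_h\Psi(h)\prod_{l=1}^m\beta_l(h)\Big|^{2^m}\leq \E_{h^0,h^1\in\mathcal{H}^m}\prod_{\omega\in\{0,1\}^m}\mathcal{C}^{|\omega|}\Psi(h^\omega),
\end{equation}
where $h^\omega=(h_1^{\omega_1},\dots,h_m^{\omega_m})$ and $\mathcal{C}$ is complex conjugation. Next, suppose that $|g_1|\leq\mu_1$ and $|g_2|\leq\mu_2$. Applying the inequality in $(x,s)$ and then in $(x,t,t')$ gives
\begin{equation}\label{wbox}
\big|\E_{x,s,t}K(x,s,t)g_1(x,s)g_2(x,t)\big|^4\leq \big(\E\mu_1(x,s)\big)^2\,\big(\E\mu_2(x,t)\mu_2(x,t')\big)\,\Box,
\end{equation}
where
\begin{multline*}
\Box=\E_{x,s,s',t,t'}\,\mu_1(x,s)\mu_1(x,s')\mu_2(x,t)\mu_2(x,t')\\
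\times K(x,s,t)\overline{K(x,s,t')}\,\overline{K(x,s',t)}K(x,s',t').
\end{multline*}

Finally, $Q$ is a large parameter, $o(1)$ refers to $Q\to\infty$, and
\[
z=\frac{\log Q}{\log\log Q},\qquad W=\prod_{p\leq z}p=Q^{o(1)},\qquad B=\frac{\varphi(W)}{W}\log Q\asymp\frac{\log Q}{\log z}.
\]
A large $W$ was combined with the Maynard--Tao sieve in \cite{BFM}. Our $z$ is chosen so that every non-zero integer $\Delta$ of size $Q^{O(1)}$ satisfies
\begin{equation}\label{singular}
\sum_{p\mid\Delta,\ p>z}\frac1p\leq\sum_{z<p\leq\log Q}\frac1p+O\Big(\frac1{\log\log Q}\Big)=o(1).
\end{equation}

\section{Results used in the proofs}

Besides the Siegel--Walfisz theorem, the fundamental lemma of the sieve and the multiplicative large sieve (see Chapters 5--7 of \cite{IK}), we need three known results. The first is Weil's bound. By an \emph{$n$-term function} modulo $q$ we mean a function
\[
R(x)=\sum_{l=1}^n\frac{c_l}{x+\sigma_l},\qquad c_l,\sigma_l\in\F_q,
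\]
where zero coefficients are allowed. We call it \emph{non-trivial} if some coefficient is non-zero after terms with equal $\sigma_l$ have been collected.

\begin{proposition}\label{weil}
If $R$ is a non-trivial $n$-term function modulo $q$ and $\lambda\in\F_q$, then $\sum_{x\in\F_q}e_q(R(x)+\lambda x)\ll_n q^{1/2}$.
\end{proposition}
\begin{proof}
See Theorem 2 of \cite{MM}. The poles contribute at most $n$.
\end{proof}

The second is the flattening lemma of Bourgain and Gamburd, which rests on Helfgott's product theorem \cite{He}. Norms are taken with respect to counting measure.

\begin{proposition}\label{flat}
For every $\gamma>0$ there is a $\gamma'>0$ such that the following holds for large primes $q$. Let $\mu$ be a symmetric probability measure on $\SL_2(\F_q)$ which gives mass less than $q^{-\gamma}$ to every coset of every proper subgroup. If $\|\mu\|_2>q^{-3/2+\gamma}$, then $\|\mu*\mu\|_2<q^{-\gamma'}\|\mu\|_2$.
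\end{proposition}
\begin{proof}
This follows from Proposition 2 of \cite{BG}.
\end{proof}

The third is the usual mean value from Selberg's sieve.

\begin{proposition}\label{mean}
For fixed $u>0$ we have
\[
\sum_{r\leq Q^u,\ (r,W)=1}\frac{\mu^2(r)}{\varphi(r)}=(u+o(1))B.
\]
\end{proposition}
\begin{proof}
Apply Lemma 6.1 of \cite{Ma}. The parameter $L$ there is $O(\log z)$.
\end{proof}

\section{Two estimates for modular inverses}

The $q$-analogue of van der Corput's method \cite{HB} removes a prime $q$ from a modulus by shifting the variable by multiples of $q$. In the next lemma the sum is too short for even one such shift. We divide the variable by small integers modulo $q$ instead. Dilations by small integers also underlie the treatment of Kloosterman fractions by Duke, Friedlander and Iwaniec \cite{DFI}.

\begin{lemma}\label{kloos}
For all $r,n\geq1$ there is a $\delta(r,n)\in(0,1)$ with the following property. Let $q_1,\dots,q_r\in(Q,2Q]$ be distinct primes, let $R_i$ be an $n$-term function modulo $q_i$, and suppose that $R_1$ is non-trivial. Then for any real $\alpha$ and any interval $I$ of at most $Q$ integers,
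\[
\sum_{x\in I}e(\alpha x)\prod_{i=1}^re_{q_i}(R_i(x))\ll_{r,n}Q^{1-\delta(r,n)}.
\]
\end{lemma}

\begin{proof}
We use induction on $r$. The case $r=1$ follows from \eqref{completion} and Proposition \ref{weil}. Let $r\geq2$, and write $q=q_r$ and $R_r(x)=\sum_l c_l/(x+\sigma_l)$. After a translation we may assume that $I\subset[0,q)$. Define $\Psi$ on $\F_q$ by
\[
\Psi(x)=1_I(x)e(\alpha x)\prod_{i<r}e_{q_i}(R_i(x))\qquad(0\leq x<q).
\]
We must bound $\Sigma=\E_{x\in\F_q}\Psi(x)e_q(R_r(x))$.

Put $m=2n$, $\delta'=\delta(r-1,2^mn)$ and $S=Q^{\delta'/2^{m+1}}$. For integer vectors $h\in(S,2S]^m$ let
\[
s(h)=h_1+\dots+h_m,\qquad \sigma(h)=\sum_{l=1}^n\sigma_l(h_l+h_{n+l}).
\]
For each $h$ substitute $x=(b-\sigma(h))/s(h)$, where $b$ runs over $\F_q$. Then $x+\sigma_l=Y_l/s(h)$, where $Y_l=b-\sigma(h)+\sigma_ls(h)$ depends on neither $h_l$ nor $h_{n+l}$. In the identity
\[
\frac{c_l}{x+\sigma_l}=\frac{c_lh_l}{Y_l}+\frac{c_l(s(h)-h_l)}{Y_l}
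\]
the first term is therefore independent of $h_{n+l}$, and the second is independent of $h_l$. Averaging over $h$, and using H\"older's inequality in $b$ and then \eqref{box}, we obtain
\begin{equation}\label{differenced}
|\Sigma|^{2^m}\leq\E_{h^0,h^1}\,\frac1q\sum_{0\leq b<q}\ \prod_{\omega\in\{0,1\}^m}\mathcal{C}^{|\omega|}\Psi(x_\omega).
\end{equation}
Here, with $s_\omega=s(h^\omega)$ and with $\sigma(h^\omega)$ represented in $[0,q)$, the integers $x_\omega\in[0,q)$ and $j_\omega\in[0,s_\omega]$ are defined by
\[
s_\omega x_\omega=b-\sigma(h^\omega)+j_\omega q.
\]

Fix $h^0$ and $h^1$. There are $O(S^{2^m})$ possible vectors $(j_\omega)$. The $b$ that give a particular vector, and have all $x_\omega\in I$, form a progression $b_1+\Pi y$. Its difference $\Pi$ is the least common multiple of the $s_\omega$, which is coprime to every $q_i$, and $y$ runs over an interval of at most $Q$ integers. On this progression $x_\omega=x_\omega(b_1)+(\Pi/s_\omega)y$. Up to a constant of modulus $1$, the product in \eqref{differenced} thus equals
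\[
e(\alpha'y)\prod_{i<r}e_{q_i}(R_i'(y)),
\]
where the $R_i'$ are $2^mn$-term functions. By induction, the progressions on which $R_1'$ is non-trivial contribute $O(S^{2^m}Q^{-\delta'})=O(Q^{-\delta'/2})$ to \eqref{differenced}.

It remains to count the $b$ in the other progressions. Fix a pole $-\tau_0$ of $R_1$ with non-zero coefficient. If $R_1'$ is trivial, then the corresponding pole of the factor $\omega=0$ must coincide with a pole of another factor. Hence for some $\omega\neq0$ and some pole $-\tau$ of $R_1$ we have
\[
s_0(x_0+\tau_0)\equiv s_\omega(x_\omega+\tau)\pmod{q_1}
\]
throughout the progression. Given $\omega$ and $\tau$, this determines $s_0x_0-s_\omega x_\omega$ modulo $q_1$. The same integer is determined modulo $q$, independently of $b$, by the definition of the $x_\omega$. Since it is $O(SQ)=o(qq_1)$, it has only one possible value. This confines $x_0$ to one class modulo $s_\omega/(s_0,s_\omega)$. As $x_0$ determines $b$, there are $O(q(s_0,s_\omega)/s_\omega)$ such $b$.

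One of the variables in $s_0$ does not occur in $s_\omega$. The average of $(s_0,s_\omega)$ over this variable is at most a constant times the number of divisors of $s_\omega$, which is $O(S^{1/2})$. Altogether $|\Sigma|^{2^m}\ll Q^{-\delta'/2}+S^{-1/2}$, and the lemma follows.
\end{proof}

From now on $\delta_0=\min_{r\leq8}\delta(r,8)$, an absolute constant. The next lemma is essentially due to Bourgain \cite{Bo}. We give the proof because we need complex weights.

\begin{lemma}\label{hyperbola}
For every $\epsilon>0$ there is a $\delta_1(\epsilon)>0$ with the following property. For $i=1,2$ let $T_i\subset\F_q$ with $|T_i|\geq q^\epsilon$, and let
\[
u_i(x)=\E_{s\in T_i}c_i(s)v_i(x+s),\qquad |c_i|\leq 1,\quad |v_i|\leq1.
\]
Then for every $a\neq0$,
\[
\E_{x\in\F_q}u_1(x)u_2(a/x)=(\E u_1)(\E u_2)+O_\epsilon(q^{-\delta_1(\epsilon)}).
\]
\end{lemma}

\begin{proof}
Rescaling $v_2$ and $T_2$, we may take $a=-1$. The formula is exact when $v_2$ is constant, so we may assume that $\E v_2=0$ and $|v_2|\leq2$. Extend the $v_i$ to the projective line by $v_i(\infty)=0$. Let $\mathcal{N}\subset\SL_2(\F_q)$ be the group of matrices $n(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, and consider the random element
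\[
g=n(s_2)\begin{pmatrix}0&-1\\1&0\end{pmatrix}n(-s_1),\qquad s_1\in T_1,\ s_2\in T_2.
\]
Our average equals $q^{-1}\sum_yv_1(y)Mv_2(y)+O(1/q)$, where
\[
Mv(y)=\E\, c_1(s_1)c_2(s_2)v(gy).
\]
It suffices to bound the norm of $M$ on functions of mean zero. These form an irreducible representation of dimension $q$, because the action on the projective line is doubly transitive.

Let $\Gamma$ be a proper subgroup. We claim that $g$ lies in any given left coset of $\Gamma$ with probability at most $q^{-\epsilon}$. If $\mathcal{N}\not\subset\Gamma$, then $\mathcal{N}\cap\Gamma$ is trivial, so each $s_2$ allows at most one $s_1$. If $\mathcal{N}\subset\Gamma$, then two values of $s_2$ giving the same coset would put a non-trivial lower unipotent matrix in $\Gamma$. Together with $\mathcal{N}$, such a matrix generates $\SL_2(\F_q)$. This proves the claim.

Let $\mu$ be the law of $g^{-1}g'$, where $g'$ is an independent copy of $g$. Every convolution power of $\mu$ is symmetric and gives mass at most $q^{-\epsilon}$ to each coset of a proper subgroup. Repeated use of Proposition \ref{flat}, with $\gamma=\min(\epsilon,1)/4$, gives an $l=O_\epsilon(1)$ such that $\|\mu^{*l}\|_2\leq q^{-5/4}$. The operator $(MM^*)^l$ is the image in our representation of a function on $\SL_2(\F_q)$ bounded in modulus by $\mu^{*l}$. Plancherel's formula now gives $q\|M\|^{4l}\leq q^3\|\mu^{*l}\|_2^2$, and so $\|M\|\leq q^{-1/(8l)}$.
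\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

Consider integer linear forms $\ell_j(b,q)=u_jb+v_jq$, $1\leq j\leq k$, and a number $0<\gamma\leq1$. We call this system \emph{admissible} if the following hold.
\begin{itemize}
\item The $u_j$ are non-zero and the ratios $v_j/u_j$ are distinct.
\item We have $\ell_j(\beta,1)>0$ for $0\leq\beta\leq\gamma$.
\item For every prime $p$, the number $\rho(p)$ of roots of $\prod_j\ell_j(b,1)$ modulo $p$ is less than $p$.
\end{itemize}

\begin{theorem}\label{general}
For every $0<\epsilon<1$ there is a $k$ such that the following holds for each fixed admissible system of $k$ forms. For all but $O(X^\epsilon)$ primes $q\leq X$, and every $a\in G_q$, there are integers $1\leq b,b'\leq\gamma q$ and indices $i,j$ such that $bb'\equiv a\pmod q$ and both $\ell_i(b,q)$ and $\ell_j(b',q)$ are prime.
\end{theorem}

Taking $\ell_j=b+j\,k!\,q$ and $\gamma=1$ gives Theorem \ref{t1} with $C=k\cdot k!+1$. For Theorem \ref{t2}, take $\ell_j=q-2^jb$ and $\gamma=2^{-k-1}$, and apply Theorem \ref{general} to the class $2^{-2k}a$. This gives $a\equiv2^{2k-i-j}p_1p_2$ with $p_1,p_2\leq q$.

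The rest of the section proves Theorem \ref{general}. We begin with the constants. Let
\[
\theta=10^{-3}\min\big(\epsilon,\delta_0,\delta_1(\epsilon/3)\big),\qquad\eta=10^{-3}\theta^4.
\]
The variables $r,r_j$ will run over squarefree integers coprime to $W$. Put $\tau_0=k^{-1}(\log k)^{-3/2}$ and $\tau_1=k^{-1/2}$. Let $y(r)=\log Q/\log r$ for $Q^{\tau_0}<r\leq Q^{\tau_1}$, and let $y(r)=0$ otherwise. By Proposition \ref{mean} and partial summation,
\begin{gather*}
V:=\sum_{r\leq Q^\theta}\frac1{\varphi(r)}\sim\theta B,\qquad
M_1:=\sum_r\frac{y(r)}{\varphi(r)}\sim B\log\frac{\tau_1}{\tau_0},\\
M_2:=\sum_r\frac{y(r)^2}{\varphi(r)}\sim B\Big(\frac1{\tau_0}-\frac1{\tau_1}\Big).
\end{gather*}
Write $H=M_1^2/M_2$. As $Q\to\infty$, both $kM_1/M_2$ and $V/(kH)$ tend to limits that are $O((\log k)^{-1/2})$. We may therefore fix $k=k(\epsilon)$ so that, for large $Q$,
\begin{equation}\label{choice}
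\frac{2kM_1}{\theta M_2}\leq\eta,\qquad\frac V{kH}\leq\eta,\qquad\frac1k\leq\eta,\qquad\tau_1\leq\frac\theta4.
\end{equation}
Implied constants may now depend on $\epsilon$ and on the admissible system.

Suppose that, for arbitrarily large $Q$, the conclusion of Theorem \ref{general} fails for at least $Q^\epsilon$ primes in $(Q,2Q]$. It is enough to derive a contradiction from this. Let $U=\prod_j|u_j|$. We split these primes into intervals of length $Q^{1-\epsilon/3}$ and into classes modulo $UW$. This gives a prime $q_0\in(Q,2Q]$ and a set of integers
\[
T\subset[0,Q^{1-\epsilon/3}],\qquad |T|\geq Q^{\epsilon/2},
\]
such that, for each $t\in T$, the number $q_t=q_0+UWt$ is a prime in $(Q,2Q]$ with a class $a_t$ for which the conclusion fails.

Let $N=\lfloor\gamma Q/W\rfloor-1$. From now on $\E_x$ is the average over $1\leq x\leq N$, and $s,t$ range over $T$. Given $0\leq b_0<W$, put $L_j(x)=\ell_j(b_0+Wx,q_0)$ and $h_j=Uv_j/u_j$. The $h_j$ are distinct integers, and
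\begin{equation}\label{forms}
\ell_j(b_0+Wx,q_t)=L_j(x+h_jt).
\end{equation}
For $1\leq x\leq N$ we have $1\leq b_0+Wx\leq\gamma Q$ and $L_j(x)\asymp Q$. Define $f_j:\Z\to\mathbb{R}$ by $f_j(x)=V$ if $1\leq x\leq N$ and $L_j(x)$ is prime, and by $f_j(x)=0$ otherwise.

\begin{lemma}\label{density}
We can choose $b_0$ so that $k^{-1}\sum_j\E_xf_j(x)\geq\theta+o(1)$.
\end{lemma}

\begin{proof}
Let $\mathcal{B}$ be the set of $b_0$ for which $\prod_i\ell_i(b_0,q_0)$ is coprime to $W$. Then $|\mathcal{B}|=W\prod_{p\leq z}(1-\rho(p)/p)>0$. Fix $j$, and consider the $b\in[W,(N+1)W)$ for which $\ell_j(b,q_0)$ is prime. Their number is asymptotic to $|u_j|NW/(\varphi(|u_j|)\log Q)$.

We sift out those $b$ for which $\prod_i\ell_i(b,q_0)$ has a prime factor $p\leq z$. The local density is $(\rho(p)-1)/(p-1)$ if $p\nmid u_j$, and $\rho(p)/p$ if $p\mid u_j$. Since $z\leq\log Q$, the Siegel--Walfisz theorem controls the remainders up to level $z^A$ for any fixed $A$. By the fundamental lemma, the number of remaining $b$ is asymptotic to
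\[
\frac{NW}{\log Q}\prod_{p\leq z}\frac{1-\rho(p)/p}{1-1/p}=\frac{N|\mathcal{B}|}B.
\]
Hence the average of $\E_xf_j(x)$ over $b_0\in\mathcal{B}$ is $\theta+o(1)$ for each $j$, which gives the lemma.
\end{proof}

We fix this $b_0$ and define the sieve weights. Let
\[
\xi_p(n)=\frac{1-p1_{p\mid n}}{p-1}=-\frac1{p-1}\sum_{c=1}^{p-1}e_p(cn),\qquad\xi_r=\prod_{p\mid r}\xi_p.
\]
Thus $\xi_r$ has Fourier norm at most $1$, and $\xi_r(n)=1/\varphi(r)$ when $(n,r)=1$. Selberg's weight
\[
\nu_j(x)=\frac1V\Big(\sum_{r\leq Q^\theta}\xi_r(L_j(x))\Big)^2
\]
satisfies $0\leq f_j\leq\nu_j$. For $S\subset\{1,\dots,k\}$ with $|S|\leq2$, put
\[
w_t^S(x)=\frac1{M_1^{2|S|}M_2^{k-|S|}}\Bigg(\sum_{r_1\cdots r_k\leq Q^\theta}\ \prod_{j\in S}\frac{y(r_j)}{\varphi(r_j)}\prod_{j\notin S}y(r_j)\xi_{r_j}\big(L_j(x+h_jt)\big)\Bigg)^2.
\]
Then $w_t:=w_t^\emptyset$ is a Maynard--Tao weight, and
\begin{equation}\label{atprimes}
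w_t(x)=H^{|S|}w_t^S(x)\qquad\text{if }f_j(x+h_jt)\neq0\text{ for all }j\in S.
\end{equation}
The mean of $w_t^S$ will turn out to be close to
\[
\kappa_{|S|}=\sum_{(r_j)_{j\notin S}}\ \prod_{j\notin S}\frac{y(r_j)^2}{M_2\varphi(r_j)}\Bigg(\sum_{\substack{(r_j)_{j\in S}\\ r_1\cdots r_k\leq Q^\theta}}\prod_{j\in S}\frac{y(r_j)}{M_1\varphi(r_j)}\Bigg)^2.
\]
The inner sum lies in $[0,1]$, and equals $1$ if $\prod_{j\notin S}r_j\leq Q^{\theta/2}$. The outer sum is taken against a probability measure under which each $\log r_j/\log Q$ has mean $M_1/M_2$. So Markov's inequality and \eqref{choice} give
\begin{equation}\label{kappa}
1-\eta\leq\kappa_0,\kappa_1,\kappa_2\leq1.
\end{equation}

We also need the weight of the partner $a_t/b$ of a class $b$. Working in $\F_{q_t}$, let
\[
\iota_t(x)=\frac{a_t/W^2}{x+b_0/W}-\frac{b_0}W.
\]
This is an involution, and $(b_0+Wx)(b_0+W\iota_t(x))=a_t$ for $1\leq x\leq N$. Let $\omega_t:\F_{q_t}\to\mathbb{R}_{\geq 0}$ equal $(q_t/N)w_t(x)$ for $1\leq x\leq N$ and vanish on the other classes. Put $\tilde w_t=\omega_t\circ\iota_t$, regarded as a periodic function on $\Z$. The functions $\nu_j$ and $w_t^S$ have Fourier norm at most $Q^{2\theta+o(1)}$. Hence by \eqref{completion},
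\begin{equation}\label{wiener}
\sum_{\lambda\in\F_{q_t}}|\hat\omega_t(\lambda)|\leq Q^{3\theta}.
\end{equation}

Call an integer \emph{small} if it is $O(Q^{1-\epsilon/3})$. For small $c$, we say that $\nu_j(x+c)$ \emph{uses} the pair $(j,c)$, and that $w_t^S(x+c)$ uses the pairs $(j,c+h_jt)$ with $j\notin S$. The next lemma says that our weights behave independently.

\begin{lemma}\label{independence}
Consider a product of at most $16$ factors $\nu_j(x+c)$ or $w_t^S(x+c)$, and at most $8$ factors $\tilde w_t(x+c)$. The parameters may vary from factor to factor, and every $c$ is small. Suppose that no pair $(j,c)$ is used twice, and that the factors $\tilde w_t(x+c)$ have distinct pairs $(t,c)$. Then the average over $x$ equals, up to a uniform error $o(1)$, the number obtained by replacing each $\nu_j$ by $1$, each $w_t^S$ by $\kappa_{|S|}$ and each $\tilde w_t$ by $\kappa_0$.
\end{lemma}

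\begin{proof}
Suppose first that there is no factor $\tilde w_t$. Let $n_1(x),\dots,n_m(x)$ be the forms $L_j(x+c)$ for the pairs used. Their leading coefficients have no prime factor exceeding $z$. No two of them are proportional, since the $v_j/u_j$ are distinct and $Wc=o(q_0)$. So the product $\Delta$ of their pairwise resultants is non-zero and of size $Q^{O(1)}$. Apart from a normalising factor of order $B^{-m}$, our product is
\[
\sum_{\mathbf r,\mathbf r'}\beta(\mathbf r)\beta(\mathbf r')\prod_{v=1}^m\xi_{r_v}(n_v(x))\xi_{r_v'}(n_v(x)),
\]
where $\beta(\mathbf r)=O(1)$ is supported on $r_1\cdots r_m\leq Q^{1/10}$. There are at most $Q^{1/5+o(1)}$ terms, each bounded and of period at most $Q^{1/5}$. We may therefore replace each by its mean over a period, which is a product of local means at the primes $z<p\leq Q$.

If $p$ divides just one of the numbers $r_v,r_v'$, the local mean is $0$. If it divides $r_v$ and $r_v'$ for one index $v$, and divides none of the others, the local mean is $1/(p-1)$. If it divides $r_vr_v'$ for two different indices $v$, we use $|\xi_p(n)|\leq1_{p\mid n}+1/(p-1)$. The local mean is then $O(\varepsilon_p)$, where $\varepsilon_p=p^{-2}+p^{-1}1_{p\mid\Delta}$. By \eqref{singular}, the terms in which this last case occurs for some $p$ contribute
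\[
\ll\sum_{p>z}\varepsilon_p\prod_{z<p\leq Q}\Big(1+\frac m{p-1}+O(\varepsilon_p)\Big)=o(B^m).
\]
What remains is $\sum_{\mathbf r}\beta(\mathbf r)^2/\prod_v\varphi(r_v)$, summed over pairwise coprime $r_v$. The same estimate lets us drop the coprimality condition. The sum then factorises, and after normalisation it is the stated product.

In particular $\hat\omega_t(0)=\kappa_0+o(1)$. In the general case we expand
\[
\tilde w_t(x+c)=\sum_\lambda\hat\omega_t(\lambda)e_{q_t}(\lambda\iota_t(x+c)).
\]
The term with all frequencies zero gives the main term. In any other term we collect the phases with the same modulus. Their poles are distinct, so for at least one modulus we get a non-trivial $8$-term function. We expand the remaining weights into linear phases and apply Lemma \ref{kloos}. By \eqref{wiener}, these terms contribute at most $Q^{72\theta-\delta_0+o(1)}=o(1)$.
\end{proof}

The products of weights that occur below are bounded by $Q^{72\theta+o(1)}$. This has two consequences, which we use freely. Translating $x$ by a small integer changes an average $\E_x$ by $o(1)$. Also, in an average over several elements of $T$, the tuples satisfying a given non-trivial linear equation have proportion at most $1/|T|$, so they contribute $o(1)$.

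Let $\mathcal{D}=\{h_j-h_i:i\neq j\}$. For $d\in\mathcal{D}$ put
\[
P_dg(x)=\E_tg(x+dt).
\]
Call a function \emph{$j$-smoothed} if it is a linear combination of functions $P_df_j(x+c)$, with $d\in\mathcal{D}$ and $c$ small, whose coefficients are real and have total absolute value $O(1)$. Call it \emph{smoothed} if it is $j$-smoothed for some $j$. Put
\[
\Omega_t^S=w_t^S\tilde w_t-\kappa_{|S|}\kappa_0.
\]
We now show that, in the correlations we need, the weights can be replaced by their means.

\begin{lemma}\label{removal}
The following estimates hold.
\begin{enumerate}
\item[(i)] Let $g$ be smoothed, and let $g'$ be smoothed or equal to $1$. Let $\Omega$ be one of $\nu_l-1$, $w_t-\kappa_0$ and $\Omega_t^\emptyset$. Then $\E_x\Omega(x)g(x)g'(x)=o(1)$, uniformly in $t$.
\item[(ii)] If $i\neq j$ and $g$ is $j$-smoothed, then
\[
\E_{x,t}\Omega_t^{\{i\}}(x)f_i(x+h_it)g(x+h_jt)=o(1).
\]
\item[(iii)] If $i\neq j$, then
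\[
\E_{x,t}\Omega_t^{\{i,j\}}(x)f_i(x+h_it)f_j(x+h_jt)=o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we apply \eqref{wbox}, majorising each translate of an $f_j$ by the same translate of $\nu_j$. By Lemma \ref{independence} the first two factors on the right of \eqref{wbox} are $O(1)$. We shall check that the shifts occurring in $\Box$ are distinct as linear polynomials in the four variables from $T$, both for each index $l$ and for each modulus of a factor $\tilde w$. After discarding the solutions of $O(1)$ linear equations, we may then expand $\Box$ and apply Lemma \ref{independence} to each term. This replaces each factor $\Omega$ by $0$, so that $\Box=o(1)$.

For (i) we may take $g(x)=P_df_i(x+c)$ and $g'(x)=P_{d'}f_j(x+c')$. After translating $x$, the average is
\[
\E_{x,s_1,s_2}\Omega(x-ds_1-d's_2)f_j(x+c'-ds_1)f_i(x+c-d's_2)+o(1).
\]
In $\Box$, each of the four copies of $\Omega$ involves a different pair of variables, and each of the four majorants involves a different single variable. So the shifts are distinct. If $g'=1$, we argue in the same way with $d'=d$, omitting the factor $f_j$ and its majorant.

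For (ii) we may take $g(x)=P_df_j(x+c)$. After translating $x$, the average is
\[
\E_{x,s,t}\Omega_t^{\{i\}}(x-h_it-ds)f_i(x-ds)f_j\big(x+c+(h_j-h_i)t\big)+o(1).
\]
The weight $w_t^{\{i\}}$ uses the pairs $(l,(h_l-h_i)t-ds)$ with $l\neq i$. These shifts involve both $s$ and $t$, whereas those of the majorants involve one variable each. In $\Box$, the two factors $\tilde w_t$ have shifts differing by $d(s-s')$, and so do the two factors $\tilde w_{t'}$. So the shifts are again distinct.

For (iii) let $d=h_j-h_i$. We translate $x$ by $-h_it$ and use the Cauchy--Schwarz inequality with $f_i\leq\nu_i$. The square of the average is then
\[
\ll\E_{x,s,t}\,\nu_i(x)\Omega_s^{\{i,j\}}(x-h_is)\Omega_t^{\{i,j\}}(x-h_it)f_j(x+ds)f_j(x+dt)+o(1).
\]
Translating $x$ by $-ds-dt$ turns this into
\[
\E_{x,s,t}K(x,s,t)f_j(x-ds)f_j(x-dt)+o(1),
\]
where
\[
K(x,s,t)=\nu_i(x-ds-dt)\,\Omega_s^{\{i,j\}}(x-h_js-dt)\,\Omega_t^{\{i,j\}}(x-h_jt-ds).
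\]
In $\Box$ the indices $i$ and $j$ are used only by the four copies of $\nu_i$ and the four copies of $\nu_j$, whose shifts are distinct. Any other index $l$ is used with the shifts
\[
(h_l-h_j)s+(h_i-h_j)t,\qquad(h_i-h_j)s+(h_l-h_j)t,
\]
and with those obtained by putting $s'$ for $s$ or $t'$ for $t$. These eight polynomials are distinct because $h_i,h_j,h_l$ are distinct. Finally, the two factors $\tilde w_s$ have shifts differing by $d(t-t')$, and the same holds for the other three moduli by symmetry.
\end{proof}

Next we construct the dense models. For finitely supported real functions on $\Z$ let $\langle g,g'\rangle=N^{-1}\sum_{x\in\Z}g(x)g'(x)$, with associated norm $\|\cdot\|$. The $f_j$ and the smoothed functions are $O(\log Q)$, and are supported within a small distance of $[1,N]$. For any two of them we therefore have $\E_xg(x)g'(x)=\langle g,g'\rangle+o(1)$ and, if $i\neq j$,
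\begin{equation}\label{inner}
\E_{x,t}g(x+h_it)g'(x+h_jt)=\langle g,P_{h_j-h_i}g'\rangle+o(1).
\end{equation}
By $f_j\leq\nu_j$ and Lemma \ref{independence},
\begin{equation}\label{Pf}
\|P_df_j\|\leq1+o(1).
\end{equation}
Thus smoothed functions have bounded norm. The norm of $f_i$ need not be bounded. However, for smoothed $g$ we have $(\E_xf_ig)^2\leq(\E_x\nu_i)(\E_x\nu_ig^2)$, and so Lemma \ref{removal}(i) gives
\begin{equation}\label{densify}
|\langle f_i,g\rangle|\leq\|g\|+o(1).
\end{equation}

\begin{lemma}\label{model}
For each $j$ there is a $j$-smoothed function $F_j$ such that
\[
\sum_{x\in\Z}F_j(x)=\sum_{x\in\Z}f_j(x),\qquad\|F_j\|\leq1+o(1),\qquad\max_{d\in\mathcal{D}}\|P_d(f_j-F_j)\|\leq\eta.
\]
\end{lemma}

\begin{proof}
Let $A=\E_{d\in\mathcal{D}}P_{-d}P_d$. This is a convolution operator whose Fourier multiplier takes values in $[0,1]$ and equals $1$ at the zero frequency. Let $J=\lceil(k/\eta)^4\rceil$, and put
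\[
F_j=f_j-(1-A)^Jf_j.
\]
This function is $j$-smoothed and has the same sum as $f_j$. The multiplier of $1-(1-A)^J$ also lies in $[0,1]$. Hence by \eqref{densify},
\[
\|F_j\|^2\leq\langle f_j,F_j\rangle\leq\|F_j\|+o(1),
\]
which proves the second assertion.

Now let $g=A(1-A)^{2J}f_j$, which is smoothed. Since $u(1-u)^{4J}\leq1/(4J)$ on $[0,1]$, we have $\|g\|^2\leq\langle Af_j,f_j\rangle/(4J)\leq(1+o(1))/(4J)$ by \eqref{Pf}. Using \eqref{densify} again, we find for large $Q$ that
\[
\|P_d(f_j-F_j)\|^2\leq|\mathcal{D}|\,\langle A(f_j-F_j),f_j-F_j\rangle=|\mathcal{D}|\,\langle f_j,g\rangle\leq k^2J^{-1/2}\leq\eta^2.\qedhere
\]
\end{proof}

Define the normalised prime count and its model by
\[
Z_t(x)=\frac1{kH}\sum_{j=1}^kf_j(x+h_jt),\qquad\Phi_t(x)=\frac1k\sum_{j=1}^kF_j(x+h_jt).
\]
For a function $\Psi$ of $t$ and $x$ write
\[
\E^*\Psi=\E_{x,t}w_t(x)\tilde w_t(x)\Psi_t(x)=\E_t\E_{x\in\F_{q_t}}\omega_t(x)\omega_t(\iota_t(x))\Psi_t(x).
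\]
This is integration against a non-negative measure which is invariant under $x\mapsto\iota_t(x)$. On its support, both $x$ and $\iota_t(x)$ have representatives in $[1,N]$, and we always use these.

\begin{lemma}\label{variance}
For large $Q$ we have $\E^*\Phi^2\leq1+o(1)$ and $\E^*(Z-\Phi)^2\leq15\eta$.
\end{lemma}

\begin{proof}
By Lemmas \ref{removal}(i) and \ref{model}, we have $\E^*F_j(x+h_jt)^2\leq1+o(1)$. This gives the first assertion.

Put $D_j=H^{-1}f_j(x+h_jt)-F_j(x+h_jt)$, so that $Z-\Phi=k^{-1}\sum_jD_j$. By \eqref{atprimes}, the inequality $f_j^2\leq V\nu_j$ and Lemma \ref{independence},
\[
\E^*\frac{f_j(x+h_jt)^2}{H^2}\leq\frac VH\,\E_{x,t}w_t^{\{j\}}(x)\tilde w_t(x)\nu_j(x+h_jt)\leq\frac VH+o(1).
\]
So by \eqref{choice} the diagonal terms satisfy
\[
\frac1{k^2}\sum_j\E^*D_j^2\leq\frac{2V}{kH}+\frac2k+o(1)\leq4\eta+o(1).
\]

Now let $i\neq j$ and $d=h_j-h_i$. We expand $D_iD_j$ and apply \eqref{atprimes}, Lemma \ref{removal} and \eqref{inner}. This gives
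\begin{multline*}
\E^*D_iD_j=\kappa_0\kappa_2\langle f_i,P_df_j\rangle-\kappa_0\kappa_1\langle f_i,P_dF_j\rangle\\
-\kappa_0\kappa_1\langle F_i,P_df_j\rangle+\kappa_0^2\langle F_i,P_dF_j\rangle+o(1).
\end{multline*}
By \eqref{Pf}, \eqref{densify} and Lemma \ref{model}, each inner product has absolute value at most $1+o(1)$. By \eqref{kappa}, each product of two $\kappa$'s lies in $[1-2\eta,1]$. Therefore
\[
|\E^*D_iD_j|\leq|\langle f_i-F_i,P_d(f_j-F_j)\rangle|+8\eta+o(1)\leq10\eta+o(1).
\]
In the last step we applied \eqref{densify} and Lemma \ref{model} to the smoothed function $P_d(f_j-F_j)$. Adding the diagonal terms proves the lemma.
\end{proof}

We can now finish the proof. Fix $t$, write $q=q_t$, and regard the $f_j$ as functions on $\F_q$ supported on $[1,N]$. As $N=o(q)$, this does not change the values of $\Phi_t$ on $[1,N]$. Expand $\omega_t$ into its Fourier series. By \eqref{wiener}, the function $\omega_t\Phi_t$ is a linear combination, with coefficients of total absolute value $O(VQ^{3\theta})$, of functions
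\[
V^{-1}e_q(\lambda x)\,\E_sf_j(x+c+ds)=\E_s\,e_q(-\lambda ds)\,v(x+ds),
\]
where $v(x)=V^{-1}e_q(\lambda x)f_j(x+c)$ is bounded by $1$. The set $dT$ has $|T|\geq q^{\epsilon/3}$ elements modulo $q$. After translating the variable by $b_0/W$, we may apply Lemma \ref{hyperbola} to each pair of these functions. Since $V^2Q^{6\theta-\delta_1(\epsilon/3)}=o(1)$, we get
\[
\E_{x\in\F_q}(\omega_t\Phi_t)(x)\,(\omega_t\Phi_t)(\iota_t(x))=\big(\E_xw_t(x)\Phi_t(x)\big)^2+o(1).
\]
By Lemmas \ref{removal}(i), \ref{model} and \ref{density}, we have $\E_xw_t\Phi_t\geq\kappa_0\theta+o(1)$. Averaging over $t$, we conclude that for large $Q$,
\[
\E^*\Phi_t(x)\Phi_t(\iota_t(x))\geq\theta^2/2.
\]

We now replace $\Phi$ by $Z$. By the Cauchy--Schwarz inequality, the invariance of $\E^*$ and Lemma \ref{variance},
\[
\E^*Z_t(x)Z_t(\iota_t(x))\geq\frac{\theta^2}2-2\sqrt{15\eta}-15\eta+o(1).
\]
The right hand side is positive for large $Q$, because $\eta=10^{-3}\theta^4$. So there are $t\in T$ and $x,x'\in[1,N]$ with $x'=\iota_t(x)$ and $Z_t(x)Z_t(x')>0$. Put $b=b_0+Wx$ and $b'=b_0+Wx'$. Then $1\leq b,b'\leq\gamma q_t$ and $bb'\equiv a_t\pmod{q_t}$. By \eqref{forms}, some $\ell_i(b,q_t)$ and some $\ell_j(b',q_t)$ are prime. This contradicts the choice of $a_t$, and proves Theorem \ref{general}.

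\section{Proof of Theorem \ref{t3}}

Let $\delta=\min(\epsilon,\delta_0)/100$. In this section we put $P=Q^\delta$ and $N=Q^{1-2\delta}$. We look for primes $p_1\leq P$, $p_2\leq Q$ and $p_3\leq N$, whose product is then at most $Q^{2-\delta}$. Let $\alpha(m)\leq2$ be the number of representations $m=p_1p_2$ with $p_1\leq P$ and $p_2\leq Q$. For a prime $q\in(Q,2Q]$ and $b\in G_q$ put
\[
Y_q(b)=\sum_{m\equiv b\ (\mathrm{mod}\ q)}\alpha(m),\qquad\overline Y_q=\frac{\pi(P)\pi(Q)}{q-1}\asymp\frac P{\log^2Q}.
\]

Apply the large sieve to the $\lceil2/\delta\rceil$-th power of $\sum_{p\leq P}\chi(p)$. It shows that, for all but $(\log Q)^{O(1)}$ of our primes $q$, this sum has modulus at most $P/\log^3Q$ for every non-principal $\chi$ modulo $q$. For such $q$, orthogonality gives
\begin{equation}\label{var3}
\sum_{b\in G_q}(Y_q(b)-\overline Y_q)^2=\frac1{q-1}\sum_{\chi\neq\chi_0}\Big|\sum_{p\leq P}\chi(p)\Big|^2\Big|\sum_{p\leq Q}\chi(p)\Big|^2\leq\frac{P^2Q}{\log^6Q}.
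\end{equation}
Let $\mathcal{Q}$ be the set of primes $q\in(Q,2Q]$ which satisfy \eqref{var3} and have a class $a_q\in G_q$ containing none of our products $p_1p_2p_3$. It suffices to show that $|\mathcal{Q}|<Q^\epsilon$ for large $Q$, so assume the contrary.

For $q\in\mathcal{Q}$ we have $Y_q(a_q/p_3)=0$ for all $p_3\leq N$. Hence
\[
\sum_{b\in G_q}(Y_q(b)-\overline Y_q)^21_{[1,N]}(a_q/b)\geq\pi(N)\overline Y_q^2\gg\frac Q{\log^5Q}.
\]
Expand the indicator function in additive characters. By \eqref{var3}, the zero frequency contributes at most $Q/\log^6Q$. So by \eqref{completion} there is a $c_q\neq0$ such that the function $K_q(m)=e_q(c_q/m)$ satisfies
\[
\Big|\sum_{b\in G_q}(Y_q(b)-\overline Y_q)^2K_q(b)\Big|\gg\frac Q{\log^6Q}.
\]
The sum on the left equals
\[
\sum_{|j|\leq P}\sum_m\alpha(m)\alpha(m+jq)K_q(m)-2\overline Y_q\sum_m\alpha(m)K_q(m)-\overline Y_q^2.
\]
We average over $q$ and use $\overline Y_q\leq P$. This gives an integer $|j|\leq P$ and functions $g_1,g_2:\Z\to[0,2]$, supported on $[1,PQ]$ and independent of $q$, such that
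\begin{equation}\label{large}
\Sigma:=\E_{q\in\mathcal{Q}}\frac1{PQ}\Big|\sum_mg_1(m)g_2(m+jq)K_q(m)\Big|\gg P^{-3}.
\end{equation}
We remove the absolute values by multiplying each $K_q$ by a constant of modulus $1$. Below we apply Lemma \ref{kloos} after cutting the range of summation into intervals of at most $Q$ integers.

If $j=0$, the Cauchy--Schwarz inequality and Lemma \ref{kloos} give
\[
\Sigma^2\ll\E_{q,q'\in\mathcal{Q}}\E_{m\leq PQ}K_q(m)\overline{K_{q'}(m)}\ll Q^{-\delta_0}+|\mathcal{Q}|^{-1}\ll P^{-100},
\]
which contradicts \eqref{large}.

If $j\neq0$, we use the Cauchy--Schwarz inequality to remove $g_1$, and then substitute $m=x-jq-jq'$. Since $K_q$ has period $q$, we obtain
\[
\Sigma^2\ll\E_{|x|\leq3PQ}\E_{q,q'\in\mathcal{Q}}K_q(x-jq')\overline{K_{q'}(x-jq)}\,g_2(x-jq)g_2(x-jq').
\]
We apply \eqref{wbox} with $\mu_1=\mu_2=2$. This bounds $\Sigma^8$ by a constant times an average, over $q_1,q_2,q_1',q_2'\in\mathcal{Q}$, of normalised exponential sums in $x$. When the four primes are distinct, each contributes a $2$-term function. The one modulo $q_1$ is
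\[
\frac{c_{q_1}}{x-jq_1'}-\frac{c_{q_1}}{x-jq_2'},
\]
and it is non-trivial because $0<|j|<q_1$ and $0<|q_1'-q_2'|<q_1$. Lemma \ref{kloos} therefore gives
\[
\Sigma^8\ll Q^{-\delta_0}+|\mathcal{Q}|^{-1}\ll P^{-100}.
\]
This again contradicts \eqref{large}, and Theorem \ref{t3} follows by summing over dyadic ranges of $Q$.

\end{document}
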